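\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
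\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Zeros of holonomic sequences]
{Zeros of holonomic sequences: towards Rubel's question and the dynamical Mordell--Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rubel asked whether the Skolem--Mahler--Lech theorem extends to linear recurrences with polynomial coefficients. This is a case of the Dynamical Mordell--Lang Conjecture (DML). We answer the question for all recurrences of order two, except those whose normal form is defined over a totally real number field determined by the exponents at infinity. We prove DML for every birational self-map of $\A^1\times\PP^1$ lying over $x\mapsto x+1$ which has no model over $\Qb$. We obtain analogous results in every order when the projective difference Galois group is simple. No condition is imposed on the finite singularities or on the sizes of the characteristic roots. Rubel's question is not settled in full; in particular, the method does not apply to recurrences over $\Q$.
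\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$, and $K=\C(x)$. A single integer counts as an arithmetic progression. We study the following two problems.

\begin{conjecture}[Holonomic Skolem--Mahler--Lech=SML; cf.~\cite{Rub83}]\label{Conj:SML}
Let $(u_n)_{n\geq0}$ satisfy a nontrivial linear recurrence with coefficients in $\C[n]$. Then $\{n\mid u_n=0\}$ is a finite union of arithmetic progressions.
\end{conjecture}

\begin{conjecture}[Dynamical Mordell--Lang=DML; cf.~\cite{BGT16}]\label{Conj:DML}
Let $f$ be a rational self-map of a variety $X$, let $V\subseteq X$ be closed, and let $P\in X(\C)$ have a well-defined orbit. Then $\{n\mid f^n(P)\in V\}$ is a finite union of arithmetic progressions.
\end{conjecture}

SML~\ref{Conj:SML} follows from DML~\ref{Conj:DML} for the maps $(x,v)\mapsto(x+1,A(x)v)$ with $A\in\GL_d(K)$.

\begin{remark}\label{rem:known}
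\leavevmode
\begin{enumerate}[leftmargin=2em]
\item SML~\ref{Conj:SML} is known up to a set of density zero (cf.~\cite{Bez89}, \cite{Met00}).
\item Bell, Burris and Yeats \cite{BBY12} proved it when the two extreme coefficients of the recurrence are nonzero constants. Like the proof of DML~\ref{Conj:DML} for \'etale maps \cite{BGT10}, their proof uses Skolem's $p$-adic method. That method needs a prime modulo which the orbit misses the singularities. No such prime exists if a singularity lies at a rational number.
\item For the relation with Picard--Vessiot theory see \cite{Wib15}. For other cases of DML~\ref{Conj:DML} see \cite{GX20} and \cite{YZ26}.
\end{enumerate}
\end{remark}

We prove three results, Theorems~\ref{Thm_two}, \ref{Thm_ruled} and \ref{Thm_simple}. They allow arbitrary singularities and characteristic roots of equal modulus.

Consider first a recurrence
\begin{equation}\label{eq:rec}
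a(n)u_{n+1}+b(n)u_n+c(n)u_{n-1}=0,\qquad a,b,c\in\C[x]\setminus\{0\}.
\end{equation}
(If one of $a,b,c$ is zero, SML~\ref{Conj:SML} is immediate.) Its \emph{invariant} is
\[
R(x)\coloneqq\frac{a(x-1)c(x)}{b(x-1)b(x)}\in K^\times .
\]

\begin{theorem}\label{Thm_two}
Suppose that \eqref{eq:rec} has a solution with infinitely many zero terms and infinitely many nonzero terms. Then:
\begin{enumerate}[leftmargin=2em]
\item $R\in F(x)$ for a totally real number field $F$.
\item If $R=r_0+r_1x^{-1}+O(x^{-2})$ at infinity and $r_0\neq0,\frac14$, then $R\in\Q(r_0,r_1)(x)$, and all conjugates of $r_0$ exceed $\frac14$.
\end{enumerate}
In particular, SML~\ref{Conj:SML} holds for \eqref{eq:rec} whenever one of these conclusions fails.
\end{theorem}

Thus, in (2), two coefficients of the expansion of $R$ generate the field of all the others. For recurrences of Ap\'ery type this restricts the accessory parameter $b$.

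\begin{corollary}\label{Cor_Apery}
Let $a,b,c\in\C$ with $ac(a^2-4c)\neq0$ and $b/a\notin\Q(c/a^2)$. Then a solution of
\[
(n+1)^2u_{n+1}=(an^2+an+b)u_n-cn^2u_{n-1}
\]
which is not eventually zero has only finitely many zeros.
\end{corollary}

For $(a,b,c)=(1,\sqrt2,2)$, the extreme coefficients have a root modulo every prime, and the characteristic roots $(1\pm\sqrt{-7})/2$ have equal modulus in every complex embedding. So neither \cite{BBY12} nor Poincar\'e's theorem on dominant roots applies.

Next we allow an arbitrary curve in place of the condition $u_n=0$.

\begin{theorem}\label{Thm_ruled}
Let $f(x,y)=(x+1,A(x)y)$, with $A\in\PGL_2(K)$, act on $\A^1\times\PP^1$. If $f$ is not birationally conjugate to a map defined over $\Qb$, then DML~\ref{Conj:DML} holds for $f$.
\end{theorem}

We turn to arbitrary order. A matrix $A\in\GL_d(K)$ defines the system $v_{n+1}=A(n)v_n$. Two systems $A,A'$ are \emph{equivalent} if $T(x+1)A(x)=A'(x)T(x)$ for some $T\in\GL_d(K)$. Put $\End A\coloneqq A\otimes{}^t\!A^{-1}$. The difference Galois group of $\End A$ is the image in $\PGL_d$ of that of $A$; we call it the \emph{projective Galois group} of $A$.

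An algebraic group is called \emph{simple} if it is connected, non-abelian and has no nontrivial proper closed normal subgroup. The projective Galois group is simple if, for instance, $d\geq2$ and the Galois group contains $\SL_d$. The \emph{field of exponents} $F_A$ is defined in \ref{formal}.

\begin{theorem}\label{Thm_simple}
Let $A\in\GL_d(K)$ have simple projective Galois group, and let $(v_n)_{n\gg0}$ be a nonzero solution.
\begin{enumerate}[leftmargin=2em]
\item Suppose that $\End A$ is not equivalent to a system over $\Qb(x)$. Then for every closed $V\subseteq\A^1\times\PP^{d-1}$, the set $\{n\mid(n,[v_n])\in V\}$ is finite or cofinite.
\item There is a constant $C(d)$ with the following property. If $\End A$ has more than $C(d)$ pairwise inequivalent conjugates under $\Aut(\C/F_A)$, then each coordinate of $v$ has a finite or cofinite set of zeros.
\end{enumerate}
In both cases SML~\ref{Conj:SML} holds for the coordinates of $v$.
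\end{theorem}

The proofs rest on the fact that a sequence has the same zeros as each of its conjugates under $\Aut(\C)$. At a zero, every conjugate gives an asymptotic linear relation among boundedly many oscillating terms. A single relation is of little use, because its connection constants are unknown. Enough of them allow us to eliminate the oscillating terms. What remains is an identity of formal series, and this forces the recurrence to descend.

\begin{remark}
\leavevmode
\begin{enumerate}[leftmargin=2em]
\item These theorems fall short of Conjectures~\ref{Conj:SML} and \ref{Conj:DML}. A recurrence over $\Q$ has no other conjugates, and the elimination gives nothing for it.
\item Imposing conditions on several conjugates of one object is the idea behind Xie's adelic topology \cite{Xie25}; see also \cite[\S5]{JSXZ}. Our other tools are classical: the asymptotic theory of Birkhoff--Trjitzinsky, difference Galois theory, and the Goursat--Kolchin--Ribet argument.
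\end{enumerate}
\end{remark}

\section{Preliminary results}

\begin{setup}\textbf{Notation.}
Sequences which agree for large $n$ are identified, so $K$ acts on sequences. We write $\sigma$ for the shift $x\mapsto x+1$. The symbol $O(n^{-\infty})$ means $O(n^{-k})$ for every $k$. An element $\tau\in\Aut(\C)$ acts on $K$ through the coefficients and on sequences term by term. If $v$ solves the system $A$, then $\tau v$ solves $\tau A$.

Let $\cP=\bigcup_m\C((x^{-1/m}))$. Let $l$ be an indeterminate with $\sigma l=l+\log(1+1/x)$. For a sequence $g$ and $\psi\in\cP[l]$, we write $g\sim\psi$ if $\psi$ is the asymptotic expansion of $g(n)$, with $x=n$ and $l=\log n$. The leading term gives
\begin{equation}\label{eq:lead}
g\sim\psi\neq0\quad\Longrightarrow\quad |g(n)|\geq n^{-c}\ \text{ for some $c$ and all large $n$}.
\end{equation}
We regard the algebraic closure $\overline K$ as a subfield of $\cP$. Its elements are convergent series, so they define sequences.
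\end{setup}

\begin{setup}\textbf{Formal solutions.}\label{formal}
An \emph{exponential} is a quadruple $e=(\mu,\lambda,q,\alpha)$. Here $\mu\in\Q$, $\lambda\in\C^\times$, $\alpha\in\C$, and $q=\sum q_rx^r$ is a finite sum over rational $r\in(0,1)$. It defines the sequence
\[
e(n)=\Gamma(n)^\mu\lambda^n\exp(q(n))\,n^\alpha .
\]
Exponentials form a group, written multiplicatively. The numbers $\lambda,q_r,\alpha$ are the \emph{parameters} of $e$, and $(\mu,\lambda,q,0)$ is its \emph{principal part}. The \emph{size} of $e$ is the function
\[
\mu\log\Gamma(n)+n\log|\lambda|+\re q(n).
\]
Sizes are totally ordered by comparison at infinity. If $e$ has smaller size than $e'$, then $e(n)/e'(n)=O(n^{-\infty})$.

Identify $(0,1,0,r)$ with $x^r\in\cP$ for $r\in\Q$, and put
\[
\cU=\bigoplus_{e\bmod x^{\Q}}e\,\cP[l],\qquad
\sigma(e)=x^\mu\lambda\exp(\sigma q-q)(1+1/x)^\alpha e .
\]
The formal classification of difference equations says the following (cf.~\cite[Chapter~6]{vdPS97}). The ring $\cU$ has constants $\C$ and contains a Picard--Vessiot ring over $\cP$ for every system. In particular, every $A\in\GL_d(K)$ has a fundamental matrix in $\GL_d(\cU)$. Since $\sigma$ preserves the grading, we may take its columns to be
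\begin{equation}\label{eq:basis}
e_1\phi_1,\dots,e_d\phi_d,\qquad \phi_i\in\cP[l]^d .
\end{equation}
The matrix $\Phi=(\phi_1,\dots,\phi_d)$ has determinant in $\cP[l]^\times=\cP^\times$. It satisfies $A\Phi=\sigma(\Phi)\Lambda$, where $\Lambda=\diag(\sigma(e_i)/e_i)$.

We let $F_A$ be the field generated over $\Q$ by the parameters of the ratios $e_i/e_j$. The group $\Aut(\C)$ acts on $\cU$ through parameters and coefficients, fixing $l$ and the $x^r$ with $r\in\Q$. This action commutes with $\sigma$.
\end{setup}

The next lemma is classical (cf.~\cite{BT33}, \cite{Imm91}). We include a proof of the form we need, using Levinson's method as in \cite{BL87}.

\begin{lemma}\label{l:asym}
Given \eqref{eq:basis}, the sequence solutions of $A$ have a basis $y_1,\dots,y_d$ with $y_i/e_i\sim\phi_i$.
\end{lemma}

\begin{proof}
Let $\Phi_k$ be the truncation of $\Phi$ at order $x^{-k}$, with $k$ large. Below, $c$ is a constant independent of $k$, which we enlarge when necessary. We have $\Phi_k(n)^{\pm1}=O(n^c)$.

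Fix $i$ and put $\rho_j=e_j/e_i$. The substitution $y=e_i\Phi_k\zeta$ turns the system into
\[
\zeta_j(n+1)=\frac{\rho_j(n+1)}{\rho_j(n)}\zeta_j(n)+(\Delta\zeta)_j(n),
\qquad \Delta(n)=O(n^{c-k}).
\]
Call $j$ \emph{small} if $e_j$ has smaller size than $e_i$. For small $j$ there is $\gamma<1$ with $|\rho_j(n+1)/\rho_j(n)|\leq1-n^{-\gamma}$ for large $n$. For the other $j$ we have $|\rho_j(n)/\rho_j(s+1)|\leq s^c$ for $s\geq n\gg0$. Consider the equations
\begin{align*}
\zeta_j(n)&=\sum_{n_0\leq s<n}\frac{\rho_j(n)}{\rho_j(s+1)}(\Delta\zeta)_j(s)&&(j\text{ small}),\\
\zeta_j(n)&=\delta_{ij}-\sum_{s\geq n}\frac{\rho_j(n)}{\rho_j(s+1)}(\Delta\zeta)_j(s)&&(j\text{ not small}).
\end{align*}
For large $n_0$ the right side is a contraction on the bounded sequences indexed by $n\geq n_0$. Its fixed point solves the system and satisfies $\zeta_j=\delta_{ij}+O(n^{c-k})$; for small $j$, split the sum at $s=n/2$.

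We obtain solutions $y_i^{(k)}$ such that $y_i^{(k)}/e_i$ agrees with $\phi_i$ up to $O(n^{c-k})$. Fix a large $k_0$ and put $y_i=y_i^{(k_0)}$. The matrix $(y_i/e_i)_i$ has an inverse which is $O(n^c)$, so the $y_i$ form a basis.

For $k\geq k_0$ write $y_i^{(k)}-y_i=\sum_j\kappa_jy_j$. The left side is $O(n^{c-k_0}e_i)$, so $\kappa_j\rho_j=O(n^{c-k_0})$. As $k_0$ is large, $\kappa_j=0$ unless $j$ is small. Hence $(y_i^{(k)}-y_i)/e_i=O(n^{-\infty})$ for every $k$, and $y_i/e_i\sim\phi_i$.
\end{proof}

\begin{setup}\textbf{Generic conjugates.}\label{generic}
Finitely many complex numbers are the values of regular functions on an irreducible smooth affine $\Qb$-variety $B$ at a point $b\in B(\C)$ which is generic over $\Qb$. For every other generic point $b'$ there is $\tau\in\Aut(\C/\Qb)$ with $\tau b=b'$. We call $b_1,\dots,b_r$ \emph{independent} if $(b_1,\dots,b_r)$ is generic in $B^r$.

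Apply this to the coefficients of $A$. After shrinking $B$, we get a family of systems $(A_z)_{z\in B}$ with $A=A_b$ and $\tau A=A_{\tau b}$.
\end{setup}

\begin{lemma}\label{l:descent}
If $A_{b_1}$ and $A_{b_2}$ are equivalent for one independent pair $b_1,b_2$, then $A$ is equivalent to $A_z$ for some $z\in B(\Qb)$. The same holds for equivalence in $\PGL_d(K)$.
\end{lemma}

\begin{proof}
Consider the pairs $(z_1,z_2)$ for which $A_{z_1}$ and $A_{z_2}$ are related by a transformation $T$ whose entries have degree at most $\delta$. They form a constructible subset of $B^2$ defined over $\Qb$. For some $\delta$ it contains a generic point, hence a dense open subset $W$ defined over $\Qb$. Choose $z\in B(\Qb)$ in the second projection of $W$. Since $b$ is generic, $(b,z)\in W$.
\end{proof}

\section{Systems of rank two: Proofs of Theorems~\ref{Thm_two} and \ref{Thm_ruled}}

In this section $A\in\GL_2(K)$. A nonzero row vector $\ell\in\overline K^2$ is \emph{invariant} if $\sigma(\ell)A$ is proportional to $\ell$.

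\begin{lemma}\label{l:phase}
Let $v$ be a nonzero solution, and let $\ell$ be non-invariant. Suppose $\ell(n)v_n=0$ for all $n$ in an infinite set $Z$. Then for any basis \eqref{eq:basis}:
\begin{enumerate}[leftmargin=2em]
\item $e_1/e_2\notin x^\Q$, $\phi_i\in\cP^2$ and $\ell\phi_i\neq0$.
\item Write $e_1\ell\phi_1/(e_2\ell\phi_2)=\kappa e\psi$, where $\kappa\in\C^\times$, $e$ is an exponential, and $\psi\in\cP$ has leading term $1$. There is a sequence $g\sim\psi$ such that $e(n)g(n)$ is a nonzero constant for large $n\in Z$.
\item For $e=(\mu,\lambda,q,\alpha)$ we have $\mu=0$, $|\lambda|=1$ and $\re q_r=\re\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a formal solution $y$ satisfies $\ell y=0$, then also $\sigma(\ell)Ay=0$, so $y=0$. In particular $\ell\phi_i\neq0$. Write $v=c_1y_1+c_2y_2$, with $y_i$ as in Lemma~\ref{l:asym}.

If $e_1/e_2\in x^\Q$, then $\ell v/e_1$ has the nonzero expansion $\ell(c_1\phi_1+c_2(e_2/e_1)\phi_2)$. This contradicts \eqref{eq:lead}. So the formal solutions in $e_i\cP[l]^2$ form a line. The substitution $l\mapsto l+1$ commutes with $\sigma$ and acts unipotently on that line. It therefore fixes $\phi_i$, which proves (1).

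By \eqref{eq:lead} again, $c_1c_2\neq0$. Hence $\ell y_1/\ell y_2=-c_2/c_1$ on $Z$, which gives (2). It follows that $\log|e(n)|$ is bounded on $Z$, and this gives (3).
\end{proof}

The conjugates of a transcendental number under $\Aut(\C)$ are all the transcendental numbers. So a number is algebraic if its conjugates all lie on the unit circle, or all have rational real part.

\begin{proof}[Proof of Theorem~\ref{Thm_two}]
For large $n$ choose $h_n\neq0$ with $h_{n+1}=-b(n)h_n/a(n)$, and put $u_n=h_nw_n$. Then
\begin{equation}\label{eq:normal}
w_{n+1}=w_n-R(n)w_{n-1},
\end{equation}
and $w$ vanishes on an infinite set $Z$. Apply Lemma~\ref{l:phase} with
\[
v_n=\begin{pmatrix}w_n\\w_{n-1}\end{pmatrix},\qquad
A=\begin{pmatrix}1&-R\\1&0\end{pmatrix},\qquad \ell=(1,0).
\]
We get independent formal solutions $\xi_1,\xi_2$ of \eqref{eq:normal}, scaled so that $\rho\coloneqq\xi_1/\xi_2=e\psi$.

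Their Casoratian $W=\sigma(\xi_1)\xi_2-\xi_1\sigma(\xi_2)$ satisfies $W=R\,\sigma^{-1}W$. Also
\[
\sigma\rho-\rho=\frac{W}{\xi_2\,\sigma\xi_2},\qquad
\sigma\rho-\sigma^{-1}\rho=\frac{\sigma^{-1}W}{\sigma\xi_2\;\sigma^{-1}\xi_2}.
\]
Therefore $R$ is a cross-ratio:
\begin{equation}\label{eq:cross}
R=\frac{(\sigma\rho-\rho)(\sigma^{-1}\rho-\sigma^{-2}\rho)}
{(\sigma\rho-\sigma^{-1}\rho)(\rho-\sigma^{-2}\rho)} .
\end{equation}
All four factors lie in $e\cP^\times$. The right side is unchanged when $\rho$ is replaced by $1/\rho$.

Let $\tau\in\Aut(\C)$. The sequence $\tau w$ vanishes on the same set $Z$. So Lemma~\ref{l:phase} applies to it with the basis $\tau\xi_1,\tau\xi_2$, whose ratio is $(\tau e)(\tau\psi)$. By part (3), applied to all $\tau$, the parameters of $e$ are algebraic, and complex conjugation sends each $\tau e$ to its inverse.

Let $H=\{\tau\mid\tau e=e^{\pm1}\}$, and let $F$ be its fixed field. Then $F$ is contained in the number field generated by the parameters of $e$. It is totally real, because $H$ contains every conjugate of complex conjugation.

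Let $\tau\in H$, say $\tau e=e^{\epsilon}$ with $\epsilon=\pm1$. By Lemma~\ref{l:phase}(2) there are $g\sim\psi$ and $g'\sim\tau\psi$ such that $eg$ and $e^\epsilon g'$ are constant on $Z$. Thus $g'g^{-\epsilon}$ is constant on $Z$. The constant is $1$, since $g$ and $g'$ tend to $1$. By \eqref{eq:lead}, $\tau\psi=\psi^\epsilon$. Hence $\tau\rho=\rho^\epsilon$, and \eqref{eq:cross} gives $\tau R=R$. This proves (1).

In the situation of (2), let $z_1\neq z_2$ be the roots of $z^2-z+r_0$. Substitution in \eqref{eq:normal} gives the formal solutions
\[
z_i^x\,x^{a_i}\bigl(1+O(x^{-1})\bigr),\qquad a_i=\frac{r_1}{r_0-z_i^2}.
\]
Up to inversion, $e=(0,z_1/z_2,0,a_1-a_2)$. An automorphism fixing $r_0$ and $r_1$ permutes the two pairs $(z_i,a_i)$, so it lies in $H$. Therefore $F\subseteq\Q(r_0,r_1)$.

Finally, for any $\tau$ the numbers $\tau z_1$ and $\tau z_2$ are distinct, have the same modulus, and have sum $1$. They are thus non-real complex conjugates, and $\tau r_0=|\tau z_1|^2>\frac14$.
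\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Apery}]
Here
\[
\frac1R=\frac{a^2}{c}\Bigl(1+\Bigl(\frac{2b}{a}-1\Bigr)x^{-2}+\frac{b^2}{a^2}x^{-4}\Bigr).
\]
So $r_0=c/a^2\neq0,\frac14$ and $r_1=0$, while $R\notin\Q(r_0)(x)$. Apply Theorem~\ref{Thm_two}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_ruled}]
Lift $A$ to $\GL_2(K)$. After a translation in $x$, the orbit is $(n,[v_n])$ for large $n$, where $v$ is a nonzero solution of $A$.

If the orbit is not Zariski dense, then its tail lies on finitely many irreducible curves which $f$ permutes cyclically. Each of them is contained in $V$ or meets it in a finite set. The points of the orbit are distinct, so the conclusion of DML~\ref{Conj:DML} follows.

Now suppose that the orbit is dense and meets a curve $V$ infinitely often. We shall show that $f$ has a model over $\Qb$.

For large $n$, the points of $V$ above $x=n$ lie on finitely many branches $\ell=0$, with $\ell\in\overline K^2$. Choose a branch such that $\ell(n)v_n=0$ on an infinite set $Z$. Put
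\[
\ell_0=\ell,\qquad \ell_{i+1}=\sigma(\ell_i)A,
\]
so that $\ell_i(n)v_n=\ell(n+i)v_{n+i}$. If $\ell_i$ were proportional to $\ell$ for some $i\geq1$, then a whole progression of the orbit would lie in $V$. This is impossible for a dense orbit. Hence $\ell_0,\ell_1,\ell_2$ are pairwise non-proportional.

Lemma~\ref{l:phase} applies. Rescale the formal basis so that $e=e_1/e_2$ and $\psi=\ell\phi_1/\ell\phi_2$.

Let $\tau\in\Aut(\C)$. The conjugate orbit is also dense, and it lies on $\tau V$ at all times in $Z$. So there are a branch $\ell'$ of $\tau V$ and an infinite set $Z'\subseteq Z$ with $\ell'(n)\tau(v_n)=0$ on $Z'$. As before, $\ell'$ is not invariant under $\tau A$. Apply Lemma~\ref{l:phase} to the conjugate formal basis, and write
\[
\frac{\ell'\,\tau\phi_1}{\ell'\,\tau\phi_2}=\kappa x^s\psi',
\]
where $\kappa\in\C^\times$, $s\in\Q$ and $\psi'$ has leading term $1$. Part (3) gives $|\tau\lambda|=1$, $\re\tau q_r=0$ and $\re\tau\alpha=-s$. As $\tau$ is arbitrary, the parameters of $e$ are algebraic.

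From now on let $\tau\in\Aut(\C/\Qb)$. Then $\tau e=e$ and $s=0$. Divide the two relations given by Lemma~\ref{l:phase}(2) on $Z'$. As in the previous proof, \eqref{eq:lead} gives $\psi'=\psi$.

Put $\Phi'=(\kappa^{-1}\tau\phi_1,\tau\phi_2)$, and let $T$ be the class of $\Phi'\Phi^{-1}$ in $\PGL_2(\cP)$. The row vectors $\ell'\Phi'$ and $\ell\Phi$ are proportional. The matrices $\tau\Lambda$ and $\Lambda$ are proportional too, since $\tau$ fixes $e_1/e_2$. Thus, projectively,
\begin{equation}\label{eq:gauge}
\ell'T=\ell,\qquad \sigma(T)A=(\tau A)T .
\end{equation}
Define $\ell'_i$ from $\ell'$ and $\tau A$ as above. Then \eqref{eq:gauge} gives $\ell'_iT=\ell_i$ for $i=0,1,2$. So $T$ carries three distinct points of $\PP^1(\overline K)$ to three such points, and $T\in\PGL_2(\overline K)$.

Let $L\subseteq\overline K$ be the field generated over $K$ by the ratios of the entries of $T$. By \eqref{eq:gauge}, $\sigma L=L$. The branch locus of $L/K$ in $\A^1$ is thus finite and invariant under translation by $1$, hence empty. As $\A^1$ is simply connected, $L=K$.

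We have shown that $A$ is equivalent in $\PGL_2(K)$ to $\tau A$ for every $\tau\in\Aut(\C/\Qb)$. By Lemma~\ref{l:descent}, $f$ is birationally conjugate to a map defined over $\Qb$, contrary to the hypothesis.
\end{proof}

\section{Systems with simple Galois group: Proof of Theorem~\ref{Thm_simple}}

In higher rank the cross-ratio is replaced by a determinant, whose non-vanishing comes from Galois theory.

\begin{setup}\textbf{Picard--Vessiot rings.}
For a system $M$ over $K$, let $\cR(M)\subseteq\cU$ be the $K$-algebra generated by the entries of a formal fundamental matrix and the inverse of its determinant. This is a Picard--Vessiot ring of $M$. Indeed, take an abstract one, tensor it with $\cP$, and divide by a maximal difference ideal. The result is a Picard--Vessiot ring over $\cP$, so it embeds in $\cU$. The original ring has no nontrivial difference ideals, so it embeds as well. Clearly $\cR(\tau M)=\tau\cR(M)$.

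We use two facts from \cite[Chapter~1]{vdPS97}. The spectrum of $\cR(M)$ is a torsor over $K$ under the Galois group $G$. The difference modules trivialised by $\cR(M)$ form a category closed under subquotients and tensor constructions, and this category is equivalent to that of the representations of $G$.
\end{setup}

The following is the Goursat--Kolchin--Ribet argument (cf.~\cite[\S1.8]{Kat90}).

\begin{lemma}\label{l:disjoint}
Let $M_1,\dots,M_r$ have simple Galois groups and pairwise distinct rings $\cR_j=\cR(M_j)$. Then the product map $\cR_1\otimes_K\dots\otimes_K\cR_r\to\cU$ is injective.
\end{lemma}

\begin{proof}
The Galois group $G$ of $\bigoplus M_j$ is a subgroup of $\prod G_j$ which maps onto every factor. By Goursat's lemma, its image in $G_i\times G_j$ is either the whole product or the graph of an isomorphism. In the second case $M_i$ and $M_j$ generate the same tensor category, so $\cR_i=\cR_j$, which is excluded. The $G_j$ are perfect, so Ribet's lemma gives $G=\prod G_j$.

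The tensor product is the coordinate ring of a torsor under a connected group. So it is a domain, of dimension $\dim G$. It maps onto $\cR(\bigoplus M_j)$, which has the same dimension. The kernel is therefore zero.
\end{proof}

\begin{setup}\textbf{The data attached to a sequence.}\label{data}
Let $M$ be a system with simple Galois group. Let $u$ be a polynomial over $K$ in the coordinates of a sequence solution of $M$, and assume that $u$ is not eventually zero. Let $L$ be the monic recurrence operator over $K$ of least order $D$ which annihilates $u$. Its constant coefficient is nonzero, by minimality.

The difference module generated by $u$ is a subquotient of a tensor construction on the module of $M$. Hence all formal solutions of $L$ lie in $\cR(M)$. Let $S$ be a set of representatives modulo $x^\Q$ of their exponentials. Then $|S|\leq D$. We write $\alpha(e)$ for the last parameter of $e$.
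\end{setup}

\begin{definition}
A family $(\tau_j)_{j\in J}$ in $\Aut(\C)$ is \emph{separating} for $u$ if the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=2em]
\item The rings $\tau_j\cR(M)$ are pairwise distinct.
\item Let $e,e'\in S$. If $\tau_je$ and $\tau_je'$ have the same size for some $j$, then the principal part of $\tau_i(e/e')$ does not depend on $i$.
\item Let $j_1,\dots,j_r\in J$ be distinct, and let $e_1,\dots,e_r\in S$ be distinct. For a permutation $\pi$ put $\gamma_\pi=\sum_i\tau_{j_i}\alpha(e_{\pi(i)})$. Then $\re(\gamma_\pi-\gamma_{\pi'})\in\Q$ implies $\gamma_\pi=\gamma_{\pi'}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:elim}
If $u$ has a separating family with $|J|\geq D2^D$, then $u$ has finitely many zeros.
\end{proposition}

\begin{proof}
Suppose that the zero set $Z$ of $u$ is infinite. Apply Lemma~\ref{l:asym} to the companion system of $\tau_jL$, and collect the terms with the same exponential. We get
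\[
\tau_ju=\sum_{e\in S_j}(\tau_je)\,g_{j,e},\qquad g_{j,e}\sim\psi_{j,e},
\]
where $\emptyset\neq S_j\subseteq S$ records the components which occur. Each $(\tau_je)\psi_{j,e}$ is a formal solution of $\tau_jL$, so it lies in $\tau_j\cR(M)$. It is nonzero, because a solution of a companion system is determined by its first coordinate.

Let $E_j$ consist of those $e\in S_j$ for which $\tau_je$ has the largest size. Since $|J|\geq D2^D$, some set $E$ occurs as $E_j$ at least $r\coloneqq|E|$ times. Number $r$ such indices $1,\dots,r$.

Fix $e_0\in E$ and put $\beta_e=\alpha(e)-\alpha(e_0)$. By (b),
\[
\tau_j(e/e_0)=\omega_e\,x^{\tau_j\beta_e}\qquad(e\in E,\ 1\leq j\leq r),
\]
where $\omega_e$ is independent of $j$ and $\omega_{e_0}=1$. Every $\tau_ju$ vanishes on $Z$. Dividing by $\tau_je_0$, we find
\[
\sum_{e\in E}n^{\tau_j\beta_e}g_{j,e}(n)\,\omega_e(n)=O(n^{-\infty})\qquad(n\in Z,\ 1\leq j\leq r).
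\]
The coefficients of this linear system grow at most polynomially. Cramer's rule for the unknown $\omega_{e_0}=1$ gives
\begin{equation}\label{eq:small}
\theta(n)\coloneqq\det\bigl(n^{\tau_j\beta_e}g_{j,e}(n)\bigr)_{j,e}=O(n^{-\infty})\qquad(n\in Z).
\end{equation}

We now bound $\theta$ from below. For fixed $j$, the elements $(\tau_je)\psi_{j,e}$ lie in distinct graded pieces of $\cU$, so they are linearly independent over $K$. By (a) and Lemma~\ref{l:disjoint}, the $r!$ products in the expansion of $\det((\tau_je)\psi_{j,e})$ are then linearly independent over $K$. So this determinant is nonzero. Removing units from its rows and columns, we get
\[
0\neq\det\bigl(x^{\tau_j\beta_e}\psi_{j,e}\bigr)=\sum_\gamma x^\gamma\Theta_\gamma,\qquad\Theta_\gamma\in\cP[l].
\]
Here $\gamma$ runs over the distinct values of $\sum_j\tau_j\beta_{\pi(j)}$, for bijections $\pi\colon\{1,\dots,r\}\to E$.

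Correspondingly, $\theta(n)=\sum_\gamma n^\gamma\theta_\gamma(n)$ with $\theta_\gamma\sim\Theta_\gamma$. By (c), the real parts of the $\gamma$ are pairwise incongruent modulo $\Q$. So the terms with $\Theta_\gamma\neq0$ have pairwise different orders of growth, and the others are $O(n^{-\infty})$. Hence $|\theta(n)|\geq n^{-c}$ for large $n$. This contradicts \eqref{eq:small}.
\end{proof}

It remains to construct separating families.

\begin{proof}[Proof of Theorem~\ref{Thm_simple}]
Put $M=\End A$. Let $P(x,v)$ be a polynomial which is homogeneous of degree $\delta$ in $v$. For (1), it suffices to show that the zero set of $P(n,v_n)$ is finite or cofinite for every such $P$. For (2), take $P$ to be a coordinate.

Assume that $P(n,v_n)$ is not eventually zero. Choose a nonzero solution $w$ of the dual system ${}^t\!A^{-1}$. Then $w_n\neq0$ for large $n$. So for some $i$ the sequence
\[
u_n=P(n,v_n)\,w_{n,i}^{\,\delta}
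\]
is not eventually zero. It is a polynomial in the coordinates of the solution $v\otimes w$ of $M$, so \ref{data} applies. It is enough to show that $u$ has finitely many zeros.

There are finitely many simple groups of dimension at most $d^2$, and each has finitely many representations of dimension $d^2$, up to isomorphism. Hence there is a constant $c(d)$ such that
\begin{equation}\label{eq:finite}
\text{at most $c(d)$ inequivalent systems $\tau M$ share one ring $\cR(\tau M)$.}
\end{equation}

We first prove (2). Here $D\leq d^2$, and the elements of $S$ are ratios $e_i/e_j$ of exponentials of $A$, up to $x^\Q$. They are fixed by $\Aut(\C/F_A)$. So (b) and (c) hold for any family in this group. Put $C(d)=c(d)\,d^2\,2^{d^2}$. By hypothesis and \eqref{eq:finite}, we can choose $D2^D$ automorphisms in this group which satisfy (a). Proposition~\ref{p:elim} concludes the proof of (2).

For (1), choose $B$ and $b$ as in \ref{generic}, such that the coefficients of $A$ and the parameters of the elements of $S$ are regular functions on $B$. Shrink $B$ so that the parameters $\lambda$ are invertible. Let $|J|=D2^D$. We claim that almost every $(b_j)\in B(\C)^J$, for Lebesgue measure, gives a separating family. Almost every tuple is independent, so we may choose $\tau_j\in\Aut(\C/\Qb)$ with $\tau_jb=b_j$.

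Suppose that (a) fails. Then $\cR(M_{z})=\cR(M_{z'})$ for one independent pair $z,z'$. Any two independent pairs are conjugate under $\Aut(\C/\Qb)$, so the equality holds for all of them. Take $c(d)+1$ independent points. By \eqref{eq:finite}, two of the corresponding systems are equivalent. Lemma~\ref{l:descent} now shows that $M$ is equivalent to a system over $\Qb(x)$, contrary to the hypothesis.

For (b), let $(\mu,\lambda,q,0)$ be the principal part of $e/e'$. If $\lambda$ and the $q_r$ are algebraic, then all $\tau_i$ fix them. Otherwise one of them is a nonconstant function on $B$. Equality of the two sizes requires $|\lambda(b_j)|=1$ and $\re q_r(b_j)=0$ for all $r$. This happens only on a set of measure zero.

For (c), write
\[
\gamma_\pi-\gamma_{\pi'}=\sum_i\delta_i(b_{j_i}),\qquad
\delta_i=\alpha(e_{\pi(i)})-\alpha(e_{\pi'(i)}).
\]
If all $\delta_i$ are constant on $B$, the sum equals $\sum_i\delta_i=0$. Otherwise it is a nonconstant holomorphic function on $B(\C)^J$, since the $j_i$ are distinct. Its real part is then rational only on a set of measure zero.

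This proves the claim, and (1) follows from Proposition~\ref{p:elim}.
\end{proof}

\end{document}
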